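\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,body={16cm,23cm}]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{densconj}{Density Conjecture}
\newtheorem*{selconj}{Selmer Distribution Conjecture}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{Selmer groups and ranks in non-isotrivial families of elliptic curves over a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
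\maketitle

\begin{abstract}
Let $p>5$ be a prime dividing none of the first $p$ Ap\'ery numbers, for instance $p=13$. Over every rational global function field of characteristic $p$, we construct non-isotrivial families of elliptic curves whose $p^m$-Selmer groups have the distribution conjectured by Poonen--Rains and Bhargava--Kane--Lenstra--Poonen--Rains. For each $\varepsilon>0$ we obtain a family in which all but a proportion $\varepsilon$ of the fibres have rank at most one and satisfy the conjecture of Birch and Swinnerton-Dyer.
\end{abstract}

\section{Introduction}

Let $K$ be a global field and let $E$ be an elliptic curve over $K(T)$ which is non-isotrivial, meaning that $j(E)\notin K$. We order its fibres $E_t$ by the height of $t\in K$. Their ranks are expected to be as small as the root numbers permit; see Silverman~\cite{Sil85} for $K=\QQ$ and~\cite{CCH} for function fields.

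\begin{densconj}
If $E(K(T))$ has rank $r$, then $E_t(K)$ has rank $r$ or $r+1$ for all $t$ outside a set of density zero.
\end{densconj}

A finer prediction was made by Poonen and Rains~\cite{PR} for primes and by Bhargava, Kane, Lenstra, Poonen and Rains~\cite{BKLPR} for prime powers. The distribution of the kernel of a uniformly random alternating $\nu\times\nu$ matrix over $\ZZ/p^m$ has a limit as $\nu\to\infty$ through even integers, and another through odd integers~\cite{BKLPR}. Let $\pi_{p^m}$ be the average of the two.

\begin{selconj}
As $E$ runs over the elliptic curves over $K$, the group $\Sel_{p^m}(E/K)$ has distribution $\pi_{p^m}$.
\end{selconj}

Most theorems in this direction concern twists of a single curve. Among them are those of Heath-Brown~\cite{HB}, Kane~\cite{Kane}, Klagsbrun, Mazur and Rubin~\cite{KMR}, Smith~\cite{Smith}, Ellenberg and Landesman~\cite{EL}, and the recent preprint~\cite{OAI} on Goldfeld's conjecture. Feng, Landesman and Rains~\cite{FLR} allow $j$ to vary, but they let the constant field of $K$ grow. To our knowledge, the distribution $\pi_{p^m}$ has not been established for any $p>5$ in a non-isotrivial family over a fixed global field. We do so here, with $p$ equal to the characteristic.

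Consider the Ap\'ery numbers $A_n=\sum_i\binom ni^2\binom{n+i}{i}=1,3,19,147,\dots$. Call a prime $p>5$ \emph{admissible} if it divides none of $A_0,\dots,A_{p-1}$. The primes $13$, $17$ and $29$ are admissible; for $13$ the residues are $1,3,6,4,3,8,10,5,3,9,6,10,1$.

Let $q$ be any power of an admissible prime $p$ and put $K=\FF_q(\theta)$. Choose $\delta,c\in\FF_{q^2}^\times$ with $\delta^q=-\delta$ and $c^{q+1}=-1$. For an integer $N\geq1$, set
\begin{equation}\label{z_eq}
 u=\frac{\theta+\delta}{\theta-\delta},\qquad s=c\cdot\Bigl(u\cdot\Bigl(\frac{T+\delta}{T-\delta}\Bigr)^2\Bigr)^{p^N},\qquad z=us .
\end{equation}
The conjugate of $z$ over $K(T)$ is $-1/z$, so $f=z-1/z$ and $g=\delta(z+1/z)$ lie in $K(T)$. Our family is
\begin{equation}\label{family_eq}
 E\colon\quad y^2=x^3-27\delta^2(f^2+12f+16)\,x+54\delta^2g\,(f^2+18f+76).
\end{equation}
It is non-isotrivial.

\begin{thm}\label{sel_thm}
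Let $m\geq1$ and let $N$ be sufficiently large in terms of $p$ and $m$. For every finite abelian group $G$, the proportion of $t\in K$ of degree $n$ with $\Sel_{p^m}(E_t/K)\cong G$ tends to $\pi_{p^m}(G)$ as $n\to\infty$.
\end{thm}

\begin{thm}\label{rank_thm}
Let $\varepsilon>0$ and let $N$ be sufficiently large in terms of $p$ and $\varepsilon$. For each $r\in\{0,1\}$ and all large $n$, a proportion at least $\frac12-\varepsilon$ of the $t\in K$ of degree $n$ give a curve $E_t/K$ of rank $r$ which satisfies the full conjecture of Birch and Swinnerton-Dyer.
\end{thm}

The field $K$ is fixed, but the family depends on $\varepsilon$. So Theorem~\ref{rank_thm} falls short of the Density Conjecture for any single family; see section~\ref{limits_sec}.

The point of~\eqref{z_eq} is that $dz/z=du/u$ on every fibre. Substitutions which fix a derivative were used for root numbers by Conrad, Conrad and Helfgott~\cite{CCH} and for the M\"obius function by Sawin and Shusterman~\cite{SS}. We combine this idea with the description of $p$-descent by Manin maps, which goes back to Voloch~\cite{Vol} and Ulmer~\cite{Ulm}. In section~\ref{univ_sec} we construct one cohomology class from which the Selmer classes of all fibres are obtained. Sections~\ref{local_sec} and~\ref{selmer_sec} identify the Selmer group with the kernel of an alternating matrix, each entry of which depends on only two places. As with the matrices of residue symbols arising for quadratic twists, these entries can then be shown to equidistribute.

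\subsection{Notations}
We write $Q=p^m$ and $k=\overline{\FF}_p$. For a group or an \'etale sheaf $A$, we put $A/Q=A/QA$. Cohomology of finite group schemes is flat cohomology. If $E/F$ is an elliptic curve with $j\notin F^p$, then $E(F^{\rm sep})[p]=0$, and therefore
\begin{equation}\label{h1_eq}
 H^1(F,E[Q])=\bigl(E(F^{\rm sep})/Q\bigr)^{\operatorname{Gal}(F^{\rm sep}/F)} .
\end{equation}

\section{The Manin map}

Let $\cE\to\PP^1$ be the smooth locus of the minimal Weierstrass model of the universal curve over $X_1(5)$,
\[
 E_z\colon\quad y^2+(1+z)xy+zy=x^3+zx^2 .
\]
Its discriminant is $z^5D$ with $D=1-11z-z^2$, and
\[
 c_4=z^2(f^2+12f+16),\qquad c_6=-z^3(z+1/z)(f^2+18f+76).
\]
The Hodge bundle is $\cO(1)$. There are split fibres of type $I_5$ at $0$ and $\infty$, and fibres of type $I_1$ at the roots of $D$. The involution $z\mapsto-1/z$ lifts to $\cE$, and we use a lift to carry constructions from $0$ to $\infty$.

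Over $\FF_{q^2}K(T)$, the curve~\eqref{family_eq} is the quadratic twist of $E_z$ by $\delta/z$. This is $\delta c$ times a square. The norm of $\delta c$ is the non-square $\delta^2\in\FF_q$. So we have the non-trivial constant twist of $E_z$.

Over $\FF_p[[z]]$, a change of coordinates which is trivial modulo $z$ turns $E_z$ into the Tate curve with parameter $q_E=z^5+\cdots$. We write $\xi$ for the Tate coordinate of a point. Over a complete discretely valued field, Tate's formulae~\cite[V.3--4]{Sil94} show that
\begin{equation}\label{comp_eq}
 0<\ord x<\min(\ord y,\ord z)\quad\Longrightarrow\quad\ord\xi\equiv\ord x\pmod{\ord q_E}.
\end{equation}
Put $\partial=z\,d/dz$. By Beukers~\cite{Beu}, the Picard--Fuchs operator of the standard invariant differential $\omega$ is
\[
 \cL=\partial D\partial-z(3+z)=\partial^2-z(11\partial^2+11\partial+3)-z^2(\partial+1)^2 ,
\]
and $\omega=\varpi\,d\xi/\xi$ with $\varpi=\sum A_nz^n$. From $\cL(\varpi\log q_E)=0$ in characteristic zero we get $D\varpi^2\partial q_E/q_E=5$. The Hasse invariant is $H=\varpi^{1-p}$. It is a polynomial of degree less than $p$, so $H=\sum_{n<p}A_nz^n$.

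The next lemma recalls the homomorphism of Manin~\cite{Man}.

\begin{lem}\label{manin_lem}
For an $\FF_p$-algebra $R$ with a derivation $\partial$ and a point $z\in\PP^1(R)$ with $\partial z=z$, there is a functorial homomorphism $M\colon\cE(R)\to z^*\cO(1)$. It induces $\cL$ on Lie algebras, and on the Tate curve
\begin{equation}\label{manin_eq}
 M=\varpi^{-1}\partial\bigl(D\varpi^2\,\partial\xi/\xi\bigr).
\end{equation}
If $z=0$ in $R$, then $M=\partial(\partial\xi/\xi)$. If $z=\infty$, then $M/z=\pm\partial(\partial\xi/\xi)$ with a fixed sign.
\end{lem}
\begin{proof}
Over $\mathbb C$, put $M(P)=\cL\int_O^P\omega$. This is a rational function, with coefficients in $\ZZ[1/30]$, on the scheme of $2$-jets of sections of $\cE$ with respect to $\partial$. It is regular above the smooth fibres. At each finite cusp, $\omega$ is $d\xi/\xi$ times a unit killed by $\cL$. This gives a formula of the shape~\eqref{manin_eq}, so $M$ has no pole there. At $\infty$ the factor is $\pm z^{-1}\varpi(-1/z)$, which gives the assertion about $M/z$. The jet scheme is smooth over $\ZZ[1/30]$. Hence $M$ is a regular section of $\cO(1)$ on it, and we may reduce modulo $p$.
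\end{proof}

If $\partial^p=\partial$ and $h=\partial\xi/\xi$, then taking the $p$-th power of the operator $\partial+h=\xi^{-1}\partial\,\xi$ gives
\begin{equation}\label{jac_eq}
 \partial^{p-1}h=h-h^p .
\end{equation}

\begin{lem}\label{generic_lem}
Let $F$ be the separable closure of $\FF_p((z))$. On $E_z(F)$, the map $HM$ takes values in $\partial F$ and has kernel $pE_z(F)$.
\end{lem}
\begin{proof}
Put $h=d\log\xi/d\log q_E$. Then~\eqref{manin_eq} reads $HM=\partial(5\varpi^{-p}h)$. If this vanishes, then~\eqref{jac_eq} for the derivation $q_E\,d/dq_E$ gives $h\in\FF_p$. So $\xi\in q_E^{\ZZ}F^{\times p}$.
\end{proof}

\section{A universal cohomology class}\label{univ_sec}

In this section $u$ and $s$ are independent variables. Let $S$ be $\operatorname{Spec}\FF_p$ or the perfection of the affine line over $\FF_p$. Let $V$ be open in $\Gm\times S$, where $\Gm$ has coordinate $u$. Let $\mathbf P$ be the perfection of $\PP^1$, with coordinate $s$. Put $B=V\times\mathbf P$. The projection $\pr\colon B\to V$ has sections $W_0$ and $W_\infty$, given by $s=0$ and $s=\infty$.

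We pull $\cE$ back to $B$ along $z=us$ and regard it as an \'etale sheaf. It has no $p$-torsion. The derivation $\partial=u\,\partial/\partial u$ satisfies $\partial z=z$. Its kernel is $\cO_B^p$, over which $\cO_B$ is free with basis $u,\dots,u^p$.

\subsection{The sheaf $\cE/p$}

Let $\cK\subset s^*\cO(1)$ be the sheaf of sections $M$ for which $HM$ is locally in the image of $\partial$. Put $\kappa_i=-A_{p-i}/A_{p-1-i}\in\FF_p^\times$ for $0<i<p$.

\begin{lem}\label{basis_lem}
The $\cO_B^p$-module $\cK$ is free with basis $e_i=u^i(1+\kappa_iz)$, for $0<i<p$.
\end{lem}
\begin{proof}
Write $M=\sum_{i=1}^pu^iM_i$ with $\partial M_i=0$. Then $M$ lies in $\cK$ exactly when
\[
 \sum_{n=0}^{p-1}A_ns^nM_{p-n}=0 .
\]
Each $e_i$ satisfies this relation. Where $s\neq\infty$, the functions $M_1,\dots,M_{p-1}$ are coordinates on $\cK$. Where $s\neq0$, so are $M_2/s,\dots,M_p/s$. In both systems the $e_i$ form a triangular matrix with invertible diagonal.
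\end{proof}

\begin{prop}\label{modp_prop}
There is an exact sequence of \'etale sheaves on $B$
\[
 0\to(\ZZ/p)_{W_0}\oplus(\ZZ/p)_{W_\infty}\to\cE/p\xrightarrow{\ M\ }\cK\to0 .
\]
Restriction to $W_0$ identifies $(\ZZ/p)_{W_0}$ with the subgroup of $\Gm/p$ generated by $u$.
\end{prop}
\begin{proof}
Let $B'$ be the scheme $(B,\cO_B^p)$ and let $\Gamma$ be the Weil restriction of $\cE$ from $B$ to $B'$. It is a smooth group scheme. Away from $W_0\cup W_\infty$ we can use $z$ in place of $u$ as a coordinate, and then all our objects are pulled back from the $z$-line. By Lemmas~\ref{manin_lem} and~\ref{generic_lem}, the map $M$ is a homomorphism from $\Gamma$ to the vector group $\cK$.

Its differential is $\cL$, and
\[
 \cL(u^i)=i^2u^i-(11i^2+11i+3)\,su^{i+1}-(i+1)^2s^2u^{i+2}.
\]
In the coordinates of the previous proof, we see that the $\cL(u^i)$ with $1\leq i\leq p-1$ generate $\cK$ where $s\neq\infty$. The $\cL(u^i/s)$ with $0\leq i\leq p-2$ generate it where $s\neq0$. So $M$ is smooth and surjective, hence surjective on \'etale sheaves. Its kernel $\cN$ is smooth of relative dimension one.

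Let $\cE'$ be the transport of $\cE$ to $B'$ along the $p$-th power isomorphism $\cO_B\to\cO_B^p$. The Verschiebung gives a homomorphism $\cE'\to\cN$, whose image on sections is $p\cE$. Its differential sends a generator to $H$, which is non-zero in every fibre of $B\to B'$. So it is \'etale.

Over the generic point of the $z$-line it is an isomorphism by Lemma~\ref{generic_lem}. It remains one away from $z=0,\infty$, because $\cE'$ is a N\'eron model there. Over $W_0$, the group $\cN$ is the kernel of $\xi\mapsto\partial(\partial\xi/\xi)$. By~\eqref{jac_eq} this is the disjoint union of the $p$ cosets $u^i\cE'$. The same holds over $W_\infty$. Since $\cN$ is smooth, each coset lifts \'etale locally, and $\cN/\cE'$ is the sheaf in the statement.
\end{proof}

\subsection{Higher powers of $p$}

Write $\rho_0,\rho_\infty\colon\pr_*(\cE/Q)\to\Gm/Q$ for the restrictions to $W_0$ and $W_\infty$.

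\begin{lem}\label{zeta_lem}
The sections of $\cE/Q$ supported on $W_0$ form a constant sheaf $\ZZ/Q$ on $W_0$, with a generator $\zeta_0$ such that $\rho_0(\zeta_0)=u^{-5}$. Locally, $\zeta_0$ is represented by a point defined using only the root $s^{1/Q}$ of $s$. Over a complete discrete valuation ring in which $u$ is a unit and $0<\ord s<\infty$, this point has Tate coordinate $q_E^{-1}$ times a $Q$-th power.
\end{lem}
\begin{proof}
By Proposition~\ref{modp_prop} and d\'evissage, the stalks have order at most $Q$. Put $\sigma=s^{1/Q}$, and let $R$ be the strict henselisation of $\FF_p[u^{\pm1},\sigma]$ at a closed point of $\sigma=0$. Over the completion of $R$, the Tate point with coordinate $\sigma^5$ is a point $P_1=(x,y)$ such that $x/\sigma^5$ is a unit and $\sigma^6\mid y$. The point $P=QP_1$ has the unit $\sigma^{5Q}/q_E$ as a Tate coordinate, so it is a section of $\cE$.

By Artin approximation~\cite{Art} there is a pair $(P_1,P)$ over $R$ itself with $x/\sigma^5\in R^\times$, $\sigma^6\mid y$ and $QP_1=P\in\cE(R)$. The class of $P$ is supported on $W_0$. Over a valuation ring as in the statement, \eqref{comp_eq} shows that $P_1$ has a Tate coordinate $\xi_1$ of valuation $(\ord q_E)/Q$. So $P$ corresponds to the unit $\xi_1^Q/q_E$.

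Applied at the generic point of $W_0$, this gives $\rho_0(P)=u^{-5}$, which has order $Q$. Therefore $P$ generates the stalk and is determined by $\rho_0(P)$. So these local sections glue.
\end{proof}

By symmetry there is a section $\zeta_\infty$ supported on $W_\infty$.

\begin{prop}\label{const_prop}
The map $\rho_0$ is surjective, and its kernel is $(\ZZ/Q)\zeta_\infty$.
\end{prop}
\begin{proof}
By Lemma~\ref{basis_lem}, we have $R^1\pr_*\cK=0$, and $\pr_*\cK\to\cK|_{W_0}$ is an isomorphism. The kernel of $\xi\mapsto\partial(\partial\xi/\xi)$ on $\Gm/p$ is generated by $u$. So Proposition~\ref{modp_prop} gives the case $Q=p$, and it also gives $R^1\pr_*(\cE/p)=0$.

It follows that $\rho_0$ for $Q=p^m$ is a successive extension of $m$ copies of $\rho_0$ for $Q=p$. Hence it is surjective, and the stalks of its kernel have order $Q$. This kernel contains $\zeta_\infty$.
\end{proof}

For a unit $\eta$ on $V$, the inverse image $\chi(\eta)=\rho_0^{-1}(\eta)$ is thus a $\ZZ/Q$-torsor over $V$. It depends additively on $\eta$. It is trivial for $\eta=u$ by Lemma~\ref{zeta_lem}.

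Now take $S=\operatorname{Spec}\FF_p$ and $V=\Gm\setminus\{1\}$, and put $\chi=\chi(1-u)$. On $\chi\times\mathbf P$ there is a tautological section $\Xi$ of $\cE/Q$. The deck transformations change it by multiples of $\zeta_\infty$. So away from $W_\infty$ it descends to $B$.

\begin{prop}\label{chi_prop}
The cover $\chi$ is unramified at $u=0$ and $u=\infty$, and totally ramified at $u=1$.
\end{prop}
\begin{proof}
Let $S$ be the perfect affine line with coordinate $\epsilon$, and consider $\chi(1-\epsilon u)$ on the locus $\epsilon u\neq1$. For $\epsilon\neq0$, the map $(u,s)\mapsto(\epsilon u,s/\epsilon)$ preserves $z$. It identifies this torsor with the pull-back of $\chi$ along $\epsilon u$. Restricting to $u=1$, we see that $\chi$ extends across $0$, since perfection does not change \'etale covers.

The same argument with $1-\epsilon/u=(-\epsilon/u)(1-u/\epsilon)$ deals with $\infty$, because $-\epsilon$ is a $Q$-th power and $\chi(u)$ is trivial.

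As $\PP^1_k$ is simply connected, it remains to show that $\chi$ is non-trivial over $k$ when $Q=p$. Suppose that it has a section $\Xi$ over $k$. For $\xi=1-u$ we have
\[
 \partial(\partial\xi/\xi)=\frac{-u}{(1-u)^2}=\frac{-1}{1-u^p}\sum_{0<i<p}i\,u^i,
 \qquad\text{and so}\qquad M(\Xi)=\frac{-1}{1-u^p}\sum_{0<i<p}i\,e_i .
\]
Let $h\in k(u)$ be the logarithmic derivative of $\rho_\infty(\Xi)$ with respect to $\partial$. Lemma~\ref{manin_lem} and~\eqref{jac_eq} give
\[
 \partial h=\frac{\pm1}{1-u^p}\sum i\,\kappa_iu^i,\qquad h-h^p=\frac{\pm1}{1-u^p}\sum\kappa_iu^i .
\]
By the second equation, $h$ has at most a simple pole at $1$ and no other pole. So $\partial h$ is a constant multiple of $u/(1-u)^2$, and all the $\kappa_i$ are equal. But $\kappa_{p-1}=-3$ and $\kappa_{p-2}=-19/3$ differ, since $p>5$.
\end{proof}

\section{Local computations}\label{local_sec}

Choose $N_1\geq m$ so that $\Xi$, $\zeta_\infty$ and the relations satisfied by them are defined on the line with coordinate $\sigma=s^{1/p^{N_1}}$. For $a\in\PP^1(k)$ let $K_a$ be the completion of $k(u)$ at $a$. For $\tau\in K_a^\times$, the substitution $\sigma=\tau$ gives a class $\Xi(\tau)\in H^1(K_a,E_z[Q])$ by~\eqref{h1_eq}.

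\begin{lem}\label{disc_lem}
There is an integer $N_2$ with the following properties.
\begin{enumerate}
\item If $a\in\{0,\infty\}$ and $|\ord\tau|\geq p^{N_2}$, then $\Xi(\tau)$ comes from $E_z(K_a)$.
\item If $a=1$ and $\ord\tau\geq p^{N_2}$, then $\Xi(\tau)$ comes from a point $P(\tau)$ with a Tate coordinate of valuation $1$. The map $\tau\mapsto P(\tau)$ commutes with the automorphisms of $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $F=K_a$ in the first case and $F=\FF_p((u-1))$ in the second. Let $R$ be the henselisation of the $\sigma$-line over $F$ at $0$ or, in the first case, at $\infty$. Then $\Xi$ gives a section of $\cE/Q$ over $R$. At $\sigma=\infty$ this uses that $\chi$ splits over $K_0$ and $K_\infty$, by Proposition~\ref{chi_prop}.

We have $H^1(R,\cE)=H^1(F,\Gm)=0$, so the section lifts to a point $P\in\cE(R)$. In the second case we may arrange that $P$ specialises to $1-u\in\Gm(F)$. The point $P$ lifts $\Xi$ on an \'etale neighbourhood. By the implicit function theorem it is given by power series over $F$ which converge on a small disc, where we can evaluate them at $\tau$.

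In the second case the limit point, on $y^2+xy=x^3$, has $\ord x=1$ and $\ord y=2$. The same holds for $P(\tau)$ when $\tau$ is small, and we apply~\eqref{comp_eq}.
\end{proof}

From now on $N\geq N_1+N_2$. Fix a non-constant $t\in K$ and define $s,z\in kK=k(u)$ by putting $T=t$ in~\eqref{z_eq}. Let $Z$ be the set of zeros of $s$ in $k^\times$, and $Z^*$ the set of its poles in $k^\times$.

Since $dz/z=du/u$, we have $dj\neq0$, and the component groups have order prime to $p$ outside $Z\cup Z^*$. At $a\in Z\cup Z^*$ there is an exact sequence
\begin{equation}\label{tate_eq}
 0\to\ZZ/Q\xrightarrow{\ q_E\ }K_a^\times/Q\to E_z(K_a)/Q\to0 .
\end{equation}
Here $Q$ divides $\ord q_E$, so the valuation induces a map $\gamma_a\colon E_z(K_a)/Q\to\ZZ/Q$.

Let $\overline{\Sel}\subset H^1(k(u),E_z[Q])$ be the group of classes which come from $E_z(K_a)$ for every $a$. For $r\in Z$, let $\Xi_r$ be the pull-back of $\Xi$ along
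\[
 u\longmapsto\bigl(u/r,\ (rs)^{1/p^{N_1}}\bigr).
\]
This map is compatible with $z$, so $\Xi_r\in H^1(k(u),E_z[Q])$.

\begin{prop}\label{local_prop}
The class $\Xi_r$ lies in $\overline{\Sel}$. We have $\gamma_r(\Xi_r)=1$, and $\gamma_a(\Xi_r)=0$ for $a\neq r$. The torsor of lifts of $\Xi_r$ in~\eqref{tate_eq} has a distinguished element if $a\in Z$. It is the fibre of $\chi$ at $a/r$ if $a\in Z^*$, with $\zeta_\infty$ acting as $q_E^{-1}$. All of this commutes with the automorphisms of $k$ over $\FF_{q^2}$.
\end{prop}
\begin{proof}
At $a=0$, $\infty$ and $r$, the order of $s$ is a non-zero multiple of $p^N$; this is the purpose of the factor $u$ and the square in~\eqref{z_eq}. So Lemma~\ref{disc_lem} applies there.

At any other $a$, the section $\Xi$ pulls back to an element of $\cE(\cO_a)/Q$, where $\cO_a$ is the ring of integers of $K_a$. For $a\in Z\cup Z^*$ this group is $\cO_a^\times/Q$. No choice is involved unless $a\in Z^*$. In that case we must choose a point of $\chi$ above $a/r$, and by Lemma~\ref{zeta_lem} the $Q$ choices give the $Q$ lifts.
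\end{proof}

\section{Selmer groups}\label{selmer_sec}

\begin{prop}\label{inj_prop}
The map $(\gamma_a)\colon\overline{\Sel}\to(\ZZ/Q)^{Z\cup Z^*}$ is injective.
\end{prop}
\begin{proof}
An element of order $p$ in the kernel comes from an element of the kernel for $Q=p$. So we may suppose $Q=p$. A class in the kernel is represented at every $a$ by a point of $\cE(\cO_a)$. Its image $M\in k(u)$ under the Manin map is therefore a regular section of $z^*\cO(1)$. It vanishes at $u=0$ and $u=\infty$ by the last assertions of Lemma~\ref{manin_lem}, applied to the residue fields.

The computation in Lemma~\ref{basis_lem} only used $\partial s=0$. It gives $M=\sum C_ie_i$, where the $C_i\in k(u^p)$ are regular on $\Gm$. At $u=0$ and $u=\infty$, the section $e_i$ is $u^i$ times a generator of $z^*\cO(1)$. The non-zero terms of the sum then have distinct valuations modulo $p$, so each term vanishes at both points. Hence $C_i$ is regular at $0$ and vanishes at $\infty$. Thus $M=0$, and the class is zero because $M$ is injective on $E_z(k(u)^{\rm sep})/p$, as we saw in the proof of Proposition~\ref{modp_prop}.
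\end{proof}

Let $\Phi$ be the Frobenius of $kK/K$. It acts on points of the $u$-line by $r\mapsto r^{-q}$, and it exchanges $Z$ and $Z^*$. It acts on $\overline{\Sel}$ through the $K$-structure $E_t$. Since $E_t$ becomes the constant twist of $E_z$ over $\FF_{q^2}(u)$, we have
\begin{equation}\label{frob_eq}
 \Phi^2\,\Xi_r=-\Xi_{r^{q^2}} .
\end{equation}
The places $w$ of $K$ below $Z\cup Z^*$ correspond to the orbits of $\Phi^2$ in $Z$. Let $d_w$ be the size of the orbit and choose a point $r_w$ in it. Then $\deg w=2d_w$, and $E_t$ has split reduction at $w$ exactly when $d_w$ is even. Let $\Sigma$ be the set of these split places.

Let $r,r'\in Z$ have even degrees $d,d'$ over $\FF_{q^2}$, and put $l=\operatorname{lcm}(d,d')$. For $a\in\FF_{q^{2l}}\setminus\{0,1\}$, let $\chi_l(a)\in\ZZ/Q$ be the element by which the Frobenius of $\FF_{q^{2l}}$ acts on the fibre of $\chi$ at $a$. Define
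\[
 \langle r,r'\rangle=\sum_{i\bmod\gcd(d,d')}(-1)^i\,\chi_l\bigl(r^{-q^{2i}}\,r'^{-q}\bigr).
\]
As $\chi$ is defined over $\FF_p$, we have $\chi_l(a^q)=\chi_l(a)$. So the terms depend only on $i$ modulo $\gcd(d,d')$.

\begin{thm}\label{matrix_thm}
The matrix $\mathbf B=\bigl(\langle r_v,r_w\rangle\bigr)_{v,w\in\Sigma}$ is alternating, and the maps $\gamma_{r_w}$ identify $\Sel_Q(E_t/K)$ with its kernel.
\end{thm}
\begin{proof}
Raising the argument of the $i$-th term of $\langle r',r\rangle$ to the power $q^{1-2i}$ gives the argument of the $(1-i)$-th term of $\langle r,r'\rangle$. The two terms have opposite signs. As $p$ is odd, $\mathbf B$ is alternating.

By Propositions~\ref{local_prop} and~\ref{inj_prop}, the classes $\Xi_r$ and $\Phi\,\Xi_r$ for $r\in Z$ form a basis of $\overline{\Sel}$. By~\eqref{frob_eq}, the invariants of $\Phi$ have the basis
\[
 \eta_v+\Phi\eta_v\quad(v\in\Sigma),\qquad\text{where}\qquad\eta_v=\sum_{i\bmod d_v}(-1)^i\,\Xi_{r_v^{q^{2i}}} .
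\]
By~\eqref{h1_eq}, these invariants form a subgroup of $H^1(K,E_t[Q])$ containing the Selmer group.

By Lang's theorem, the obstruction for an invariant class to come from a local point at a place $w$ lies in the $p$-part of the first cohomology of the component group. This vanishes unless $w\in\Sigma$. For $w\in\Sigma$, the class comes from a local point exactly when $\Phi^{2d_w}$ fixes one of its lifts in~\eqref{tate_eq}. We test this at $a=r_w^{-q}$.

The lifts of $\Phi\eta_v$ at $a$ correspond to the lifts of $\eta_v$ at $r_w$. Among these is the distinguished one. It is fixed, since $\Phi^{2d_w}$ permutes the terms of $\eta_v$ and preserves their signs. The lifts of $\eta_v$ at $a$ form the fibre at $a$ of the torsor
\begin{equation}\label{chiv_eq}
 \chi_v=\sum_{i\bmod d_v}(-1)^i\,\bigl(u/r_v^{q^{2i}}\bigr)^*\chi ,
\end{equation}
which is defined over $\FF_{q^4}$. The orbits of $\Phi^{2d_w}$ on the summands are the classes of $i$ modulo $\gcd(d_v,d_w)$. So it acts on this fibre by $\langle r_v,r_w\rangle$.
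\end{proof}

\section{The proof of the Selmer distribution}

We first show that fixing a small corner of a random matrix does not affect its kernel.

\begin{lem}\label{corner_lem}
Let $\nu\to\infty$ and $\nu_0^2=o(\nu)$. Conditioning a uniformly random alternating $\nu\times\nu$ matrix over $\ZZ/Q$ on any value of its upper left $\nu_0\times\nu_0$ block changes the distribution of its kernel by $o(1)$.
\end{lem}
\begin{proof}
Given the $\operatorname{GL}_\nu$-congruence class of the matrix $\mathbf B$, the block is the Gram matrix of a random partial basis $b_1,\dots,b_{\nu_0}$. Suppose that $\mathbf B$ has rank at least $\nu/2$ modulo $p$. Replacing the $b_i$ by independent uniform vectors changes probabilities by $O(p^{\nu_0-\nu})$.

Consider a character of the Gram matrix in which, say, the entry $(1,2)$ has a non-zero coefficient $\lambda$. Its average over $b_1$ vanishes unless $\lambda\mathbf Bb_2$ takes one prescribed value. So its mean is at most $p^{-\nu/2}$ in absolute value. Hence each block has probability $(1+o(1))\,Q^{-\nu_0(\nu_0-1)/2}$, uniformly in the class.

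The kernel modulo $p$ has average size at most $p+1$. So the remaining classes have total probability $O(p^{-\nu/2})=o(Q^{-\nu_0^2})$. The lemma follows from Bayes' formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sel_thm}]
Let $t$ have degree $n$ and let $\fa$ be the divisor of zeros of $t+\delta$ on $\PP^1$ over $\FF_{q^2}$. It is effective of degree $n$ and disjoint from its conjugate. Each such divisor arises from exactly $q+1$ values of $t$. These divisors therefore make up a proportion of all effective divisors of degree $n$ which is bounded below. The set $\Sigma$ corresponds to the primes of even degree in $\fa$. Put $\nu=\#\Sigma$.

First, the parity of $\nu$ is equidistributed. We have
\[
 \sum_{\fa}(-1)^\nu X^{\deg\fa}=\prod_{\{P,\bar P\}}\Bigl(1-\frac{2(-X)^{\deg P}}{1-X^{\deg P}}\Bigr),
\]
where the product runs over pairs of distinct conjugate primes. This is $\prod_P\bigl(1-(-X)^{\deg P}\bigr)=(1+X)(1+q^2X)$ times an Euler product which converges absolutely for $|X|<1/q$. So the coefficient of $X^n$ is $o(q^{2n})$.

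Call a prime \emph{large} if its degree is even and exceeds $(\log n)^3$. The usual first and second moment estimates for the number of prime factors show that, with probability $1-o(1)$:
\begin{itemize}
\item all large primes of $\fa$ are simple, and $\nu\leq2\log n$;
\item at least $(\log n)/4p$ large primes of $\fa$ have degree congruent to $2$ modulo $2p$;
\item the number $\nu_0$ of primes in $\Sigma$ which are not large is at most $(\log n)^{1/3}$.
\end{itemize}
We condition on data of this kind, fixing the degrees of the large primes and the whole remaining part of $\fa$, together with its points $r_w$. This fixes a $\nu_0\times\nu_0$ block of $\mathbf B$. For each large prime we choose $r_w$ at random among its points.

We claim that the other entries of $\mathbf B$ are jointly uniform up to $o(1)$ in total variation. Take a non-trivial character of these entries, and a large prime $w$ which it involves. Fix all the other $r_v$. Then $r_w$ is uniform on the complement of $O(q^{d_w}+n)$ elements in $\FF_{q^{2d_w}}$. As a function of $r_w^{-q}$, the character is a constant times the trace function of the rank one sheaf attached to $\sum_{v\neq w}\lambda_v\chi_v$, where the $\lambda_v\in\ZZ/Q$ are not all zero.

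By Proposition~\ref{chi_prop} and~\eqref{chiv_eq}, this sheaf is ramified at $r_v$ whenever $\lambda_v\neq0$, and its conductor has degree $O(n)$. By Weil's bound the mean of the character is $O(nq^{-(\log n)^3})$. There are at most $Q^{\nu^2}=\exp\bigl(O((\log n)^2)\bigr)$ characters, which proves the claim.

The theorem now follows from Theorem~\ref{matrix_thm}, Lemma~\ref{corner_lem} and the equidistribution of the parity of $\nu$.
\end{proof}

\section{On the conjecture of Birch and Swinnerton-Dyer}

We use three known results about an elliptic curve over $K$. The full conjecture of Birch and Swinnerton-Dyer holds if the $p$-primary part of the Tate--Shafarevich group is finite~\cite{Mil,KT}. It also holds if the analytic rank is one~\cite{Qiu}. Finally, in the absence of rational $p$-torsion, the corank of $\Sel_{p^\infty}$ is congruent to $\dim\Sel_p$ modulo $2$~\cite[\S6]{TW}. For $E_t$ this corank is thus congruent to $\nu$.

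Corank one needs a further argument. Let $\mu_w$ be the multiplicity of $r_w$ in $\fa$, so that the fibre at $w$ has $n_w=10p^N\mu_w$ components. Put $m'=\lfloor m/2\rfloor$. If no $\mu_w$ is divisible by $p^{m'+1}$, we have a quadratic form
\[
 \varphi\colon(\ZZ/Q)^\Sigma\to\ZZ/Q,\qquad\varphi(b)=\sum_{w\in\Sigma}\frac{p^{m'}d_w}{\mu_w}\,b_w^2 .
\]

\begin{lem}\label{height_lem}
Suppose that $\Sel_{p^\infty}(E_t/K)$ has corank one, that $\varphi$ is defined, and that $\varphi(b)\neq0$ for every $b\in\ker\mathbf B$ of order $Q$. Then $E_t$ has analytic rank one.
\end{lem}
\begin{proof}
Let $X/\FF_q$ be the minimal elliptic surface of $E_t$. Let $U$ be the orthogonal complement in $H^2(X_k,\QQ_p(1))$ of the zero section and the components of the fibres. The analytic rank is the algebraic multiplicity of the eigenvalue $1$ of Frobenius on $U$~\cite{Mil}. The Kummer and Leray sequences identify the Tate module of $\Sel_{p^\infty}(E_t/K)$ with $H^2(X,\ZZ_p(1))$ modulo the zero section and the vertical classes. So a generator of this Tate module projects to an element $\beta\in U$ which spans the invariants. Its image in $\Sel_Q(E_t/K)$ has order $Q$ and corresponds to some $b\in\ker\mathbf B$.

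Over a strictly henselian local ring of the base, the Brauer group of $X$ vanishes. There, modulo any power of $p$, our class is that of a divisor whose Abel--Jacobi image is the local point of the Selmer class. Let $\tilde b_w\in\ZZ_p/n_w$ be the component of this point at $r_w$. Then $\tilde b_w\equiv b_w\pmod Q$.

Projecting away from a fibre of type $I_n$ changes the self-intersection of a class with component $i$ by $i(n-i)/n$ modulo $\ZZ_p$~\cite{Shi}. Places outside $\Sigma$ contribute nothing modulo $\ZZ_p$, because their component groups have no invariant $p$-part. Therefore
\[
 \beta\cdot\beta\equiv-\sum_{w\in\Sigma}\frac{2d_w\,\tilde b_w^2}{10p^N\mu_w}\pmod{\ZZ_p}.
\]
Since $\varphi(b)\neq0$ and $N\geq m$, the right-hand side is not in $\ZZ_p$. Hence $U=\QQ_p\beta\oplus\beta^\perp$, and $\beta^\perp$ has no invariants. So the eigenvalue $1$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank_thm}]
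We show that, for large $n$, the exceptional $t$ have a proportion which tends to zero with $1/m$.

There are $O(Q^{2(\nu-2)})$ free submodules of rank two in $(\ZZ/Q)^\nu$. Each lies in the kernel of a uniform alternating matrix with probability $Q^{-(2\nu-3)}$. So by Theorem~\ref{sel_thm}, outside a proportion $O(1/Q)+o(1)$, the group $\Sel_Q(E_t/K)$ does not contain $(\ZZ/Q)^2$. The corank is then $0$ for even $\nu$ and $1$ for odd $\nu$. In the first case the rank is zero and the conjecture holds. It remains to check that the other hypotheses of Lemma~\ref{height_lem} usually hold.

The probability that $\fa$ has a prime of multiplicity at least $p^{m'+1}$ tends to zero with $1/m$, so we may assume that $\varphi$ is defined. We condition as in the proof of Theorem~\ref{sel_thm}. Then $\varphi$ is fixed, and we may treat $\mathbf B$ as uniform outside its fixed block. With probability $1-O(p^{2\nu_0-\nu})$, no non-zero vector in the kernel of $\mathbf B$ modulo $p$ is supported on that block. So we need only consider vectors $b$ with a unit coordinate at a large prime. Each of these lies in $\ker\mathbf B$ with probability $Q^{1-\nu}$.

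At least three coefficients of $\varphi$ are units times $p^{m'}$. A unimodular ternary form modulo $p^i$ takes any given value with probability $O(p^{-i})$. So $\varphi$ has $O(Q^{\nu-1/2})$ zeros, and on average $O(Q^{1/2})$ zeros of the kind considered lie in $\ker\mathbf B$. They occur in orbits of size $Q-Q/p$ under the scalars. Hence the probability that there is one is $O(Q^{-1/2})$.

Both parities of $\nu$ have density $\frac12$, so the theorem follows on taking $m$ large.
\end{proof}

\section{Limits of the method}\label{limits_sec}

The class $\Xi$ involves $p$-power roots of $s$ whose order grows with $m$, and a given family supplies only finitely many of them. This is why we control only finitely many layers of the Selmer group in each family, and why $\varepsilon$ appears in Theorem~\ref{rank_thm}.

Admissibility is needed for Lemma~\ref{basis_lem}. If some $A_n$ with $n<p$ vanishes modulo $p$, then $\cK$ has $\cO(1)$ as a direct summand along $\mathbf P$ and is no longer free. This always happens for $p\equiv3\pmod 4$~\cite{SB}. The computations of Malik and Straub~\cite{MS} suggest that a positive proportion of primes are admissible, but we do not know how to prove that there are infinitely many.

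\end{document}
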